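\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\La}{\Lambda}

\title{Negatively curved manifolds without $L^p$-cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
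For every $p\neq 2$ in $(1,\infty)$ we construct a complete simply connected Riemannian manifold of pinched negative curvature whose $L^p$-cohomology vanishes in all degrees. For $p=2$ there is no such manifold, by Gromov's zero-in-the-spectrum theorem. Hence $2$ is the only exponent for which that theorem holds. In dimension $6$ the construction works for all $p>5/2$ and all $p<5/3$. The proof splits the chain complex of large spheres into a part that is contracted when moving outwards and a part that is contracted when moving inwards. The contractions come from stretching necks, and linear circuits keep the complexity of the splitting bounded at all scales.

\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 58A12, 53C20, 53C23, 58J50.

\vspace*{2mm}\noindent Keywords and Phrases: $L^p$-cohomology, zero in the spectrum, negative curvature, contraction, controlled chain complexes.
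\end{abstract}

\section*{Introduction}

The $L^p$-cohomology $L^pH^*(M)$ of a complete Riemannian manifold $M$ is the cohomology of the complex of $L^p$ differential forms with $L^p$ differential. Here $1<p<\infty$, and we always mean the unreduced version. Thus $L^pH^i(M)=\{0\}$ says that every closed $L^p$ form of degree $i$ has an $L^p$ primitive. For uniformly contractible manifolds of bounded geometry these spaces are quasi-isometry invariants \cite[\S 8]{Gro93}, \cite{Pan95}.

For $p=2$, vanishing in all degrees is equivalent to invertibility of the Hodge Laplacian. Whether this can happen is the zero-in-the-spectrum question of Gromov and Lott \cite{Gro86,Lot96}. Gromov showed that it cannot happen for a Hadamard manifold, that is, a complete simply connected manifold of nonpositive curvature \cite{Gro86}; see \cite{Lot96} for a proof. This article deals with the same question for the other exponents.

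\begin{ques}\label{q}
Let $M$ be a Hadamard manifold and let $1<p<\infty$. \\
$(1)$ Is there a degree $i$ such that $L^pH^i(M)\neq\{0\}$? \\
$(2)$ Is this true at least when the curvature of $M$ is pinched between two negative constants?
\end{ques}

We first recall what is known. For $p=2$, Yu extended Gromov's theorem to uniformly contractible manifolds of finite asymptotic dimension \cite{Yu97}. Farber and Weinberger showed that zero may be absent from the spectrum of a universal cover which is not contractible \cite{FW01}. The positive results rely on index theory and do not apply to $p\neq2$.

For $p\ne 2$, the known results in negative curvature point towards a positive answer. The real hyperbolic space of dimension $d$ has nonzero cohomology in degree $i$ for $(d-1)/i<p\le (d-1)/(i-1)$, and these intervals cover $(1,\infty)$ \cite{Pan08}. Every Hadamard manifold of pinched negative curvature has nonzero cohomology in degree $1$ for large $p$ \cite{Pan89}. By duality it also has nonzero cohomology for $p$ close to $1$. Gol'dshtein and Troyanov proved non-vanishing in higher degrees, in ranges of $p$ that depend on the pinching \cite{GT08}. The vanishing theorems of Pansu \cite{Pan08} and Stern \cite{Ste24} concern some of the degrees only. To our knowledge, Question \ref{q} was open for every $p\neq2$.

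We show that the answer is negative for every $p\neq2$.

\begin{thm}\label{main}
Let $d\geq6$ and let $J$ be a compact interval contained in $(p_d,\infty)$, where
\[
p_d=\frac{d-1}{\lfloor d/2\rfloor-1}.
\]
There is a complete Riemannian manifold $M$, diffeomorphic to $\R^d$, with sectional curvature between two negative constants, such that
\[
L^pH^i(M)=\{0\}\quad\text{for all } i\geq 0,
\]
whenever $p\in J$ or $p/(p-1)\in J$.
\end{thm}

We have $p_6=5/2$, and $p_d\to2$ as $d\to\infty$. Together with Gromov's theorem, this gives a complete answer to Question \ref{q}.

\begin{cor}\label{cor}
Each part of Question \ref{q} has a positive answer if and only if $p=2$. Moreover, for every compact subset of $(1,\infty)\setminus\{2\}$, there is a single Hadamard manifold of pinched negative curvature whose $L^p$-cohomology vanishes in all degrees for all $p$ in that subset.
\end{cor}

By the results recalled above, no such manifold can work for all $p$ close to $1$, or for all large $p$. Note also that vanishing does not interpolate: our manifolds have no cohomology for two conjugate exponents, but they have some for $p=2$. We make no claim about universal covers of closed manifolds, or about dimensions less than $6$.

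We now describe the proof. Put $n=d-1$ and choose $k$ with $2k<n<kp$. Such a $k$ can only exist when $p>2$. The manifold $M$ is a cone over an increasing sequence of metrics $g_j$ on the sphere $S^n$. We give chains the $\ell^q$-norm, where $q$ is conjugate to $p$. At each level we cut the chain complex of $(S^n,g_j)$ into a lower half $D_j$, in degrees $\leq k$, and an upper half $E_j$, in degrees $\geq k$. If the maps $D_j\to D_{j+1}$ and $E_{j+1}\to E_j$ are contracting homotopy equivalences, two geometric series show that the cohomology vanishes. Contraction arguments of this kind go back to Pansu \cite{Pan08}; see also Cornulier and Tessera \cite{CT11}.

Since $n<kp$, rescaling the metric contracts the upper half. It may dilate the lower half. Since $2k<n$, the lower half can be pushed into a hypersurface which the upper half does not see. Stretching a neck along this hypersurface contracts the lower half as much as we want, at no cost for the upper half. Similar necks appear in the theory of systolic freedom \cite{BK98}.

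The main difficulty is to repeat this step with uniform constants. The new metric has many more cells, and each must be assigned to one of the two halves without changing their homotopy types. The natural way to do so uses dense matrices. We compute these matrices by linear circuits of small density, and we replace each circuit by a sparse linear system. This last device is classical in algebraic complexity \cite{Val79}. We also use the folding trick for chain complexes \cite{Ran85} and a simple form of the thick embeddings of \cite{GG12}. Realizing a sparse chain complex by cells, as we do in Section \ref{s:sep}, is close in spirit to \cite{FH21}.

The article is organized as follows. Section 1 contains preliminaries on chain complexes over the sphere. Section 2 states the inductive step and deduces Theorem \ref{main} from it. Section 3 contains the two geometric constructions. Section 4 introduces circuits and proves the inductive step.

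\tableofcontents

\section{Chain complexes over the sphere}

This section fixes the notation and collects some quantitative versions of standard facts.

We fix integers $k\geq2$ and $n\geq2k+1$, and a compact interval $J\subset(n/k,\infty)$. For Theorem \ref{main} one takes $n=d-1$ and $k=\lfloor d/2\rfloor-1$. We write $Y=S^n$. A constant is \textit{universal} if it depends only on $n$, $k$ and $J$. The letter $c$ denotes positive universal constants, which may change from line to line. Throughout, $p\in J$ and $q=p/(p-1)$.

\subsection{Flat metrics and nerves}

Put $m=n+3$ and fix a small $\e_0=\e_0(n)>0$.

\begin{defn}
A smooth metric $g$ on $Y$ is \textit{$R$-flat} if every point is the centre of a chart, defined on the Euclidean ball of radius $10R$, in which $R^{|a|}|\p^a(g_{ij}-\delta_{ij})|\leq\e_0$ for all $|a|\leq m$. We call these \textit{flat charts}.
\end{defn}

We take $\e_0$ so small that flat charts are $1.01$-bi-Lipschitz, that balls of radius $\leq R$ are strongly convex, and that in these balls Riemannian centres of mass are defined and Lipschitz in the weights \cite{Kar77}. By the transformation rule for Christoffel symbols, transitions between flat charts have bounded derivatives up to order $m+1$. If $g$ is $R$-flat, then $\lambda^2g$ is $\lambda R$-flat. Suppose that every point is the centre of a chart of radius $\ell$ in which $c^{-1}\leq g\leq c$ and $\ell^{|a|}|\p^ag_{ij}|\leq c$ for $|a|\le m$. Then $g$ is $(\ell/c')$-flat, where $c'$ depends only on $c$ and $n$.

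\paragraph{Based spaces}
A \textit{based space} is a finite-dimensional real vector space with a basis, each element of which is located at a point of $Y$. It carries the $\ell^q$-norm. For a linear map $u$, we write $\|u\|$ for the supremum of its operator norms over $p\in J$. We use three measures of size.
\begin{itemize}
\item A based space has \textit{density} $\leq N$ if each closed unit ball contains at most $N$ basis elements.
\item A linear map has \textit{range} $\leq r$ if its nonzero entries connect basis elements at distance $\leq r$.
\item A linear map $u$ has \textit{height} $\leq N$ if, for some power of two $N'\leq N$, the entries of $N'u$ are integers of absolute value $\leq N$.
\end{itemize}
The first two notions depend on the metric, which we specify when needed. By Schur's test, bounds on density, range and height give a bound on the norm, which is polynomial in the density and the height.

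\paragraph{Nerves}
Given an $R$-flat metric with $R\geq10$, we choose a maximal $\frac12$-separated set and call $T$ the nerve of the cover by open unit balls centred on it. Each simplex is located at one of its vertices. We write $C=C(T)$ for the oriented real chain complex, with augmentation $\e$. The dimension and the density of $T$ are bounded in terms of $n$.

\paragraph{Homological conventions}
The cone of a chain map $\phi:D\to C$ is $\Cone(\phi)_i=C_i\oplus D_{i-1}$, with $\p(z,x)=(\p z+\phi x,-\p x)$. We say \textit{equivalence} for chain homotopy equivalence. We use the following standard facts.
\begin{itemize}
\item[(H1)] A chain map is an equivalence if and only if its cone is contractible. A map of cones induced by two equivalences is an equivalence.
\item[(H2)] A degreewise split injection $f:D\to F$ is an equivalence if and only if its cokernel is contractible. In this case $F=f(D)\oplus N$, where $N$ is a subcomplex with a contraction $h$ such that $h^2=0$.
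\end{itemize}
In these statements, the maps and homotopies produced are fixed sums of products of the given ones. Hence bounds on norms, ranges and heights pass to them.

\subsection{Filling and change of metric}

\begin{lem}\label{fill}
Let $g$ be $R$-flat and let $1\le r\le R/2$. \\
$1.$ Reduced cycles located in a ball of radius $r$ bound chains located in the concentric ball of radius $r+2$. The filling is given by a linear map whose entries are integers, bounded in terms of $r$ and $n$. \\
$2.$ There is $r'=r'(r,n)$ such that the following holds if $R\geq r'$. Let $Z$ be a based complex of density $\leq N$, where $N\ge2$, in nonnegative degrees bounded in terms of $n$. Let $u:Z\to C$ be a chain map with $\e u=0$. Suppose that $u$ and $\p_Z$ have range $\leq r$ and height $\leq N$. Then $u=\p h+h\p$, where $h$ has range $\leq r'$ and height $\leq N^{r'}$. If $u$ and $\p_Z$ have integer entries, so has $h$.
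\end{lem}

\begin{proof}
Let $B$ be the concentric ball of radius $r+1$. The simplices whose balls have a common point in $B$ form the nerve of a cover of $B$ by convex sets. This subcomplex is contractible, and there are finitely many possibilities for its isomorphism type. This proves 1. For 2, argue by induction on the degree, defining $h(x)$ on a basis element as the filling of $u(x)-h(\p x)$.
\end{proof}

A \textit{ladder} of length $s$ is a sequence of $R$-flat metrics $g^0,\dots,g^s$ such that $g^t\leq g^{t+1}\leq4g^t$. Let $C^t$ be the complex of a nerve of $g^t$. Sending each vertex to a nearby vertex and using Lemma \ref{fill}, we obtain chain maps
\[
\iota_t:C^t\to C^{t+1},\qquad \pi_t:C^{t+1}\to C^t,
\]
which preserve the augmentations, and homotopies $\pi_t\iota_t\simeq1$ and $\iota_t\pi_t\simeq1$. All these maps have integer entries, and their ranges and heights are bounded in terms of $n$. Composing them gives inverse equivalences $\iota:C^0\to C^s$ and $\pi:C^s\to C^0$. The two resulting homotopies are sums of $s$ products of at most $2s$ of the above maps. These four \textit{ladder maps} have height $\leq c^s$. If $g^t\geq\lambda_t^2g^0$, their $g^0$-range is at most $\sum_t\lambda_t^{-1}$ times a constant depending only on $n$.

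\paragraph{Simplicial approximation}
Let $Z$ be a simplicial complex of bounded dimension. Let $\beta:|Z|\to Y$ be $N$-Lipschitz on each simplex, with $N\geq2$. After $c\log N$ barycentric subdivisions, the images of the simplices have diameter $<\frac12$. Sending each vertex $z$ to a vertex of $T$ nearest to $\beta(z)$ is then a simplicial map. We obtain a chain map $\beta_\#:C(Z)\to C$ preserving the augmentations. For a simplex $\sigma$ of $Z$, the chain $\beta_\#\sigma$ is a signed sum of at most $N^c$ simplices, whose vertices lie within $\frac12$ of $\beta(\sigma)$.

\subsection{General position}

A placement of the vertices of a simplicial complex in $Y$, with short edges, extends to the simplices by taking centres of mass.

\begin{lem}\label{gp}
Let $g$ be $R$-flat with $R\geq 100r\ge 100$. Let $Z$ be a finite simplicial complex of dimension $\leq k$ whose vertices are placed in $Y$, with edges of length $\leq r$. Suppose that at most $N\geq2$ simplices have a vertex in any given unit ball. Then the vertices can be moved by at most $1$ so that any two disjoint simplices have images at distance $\geq N^{-b}$, where $b=b(r,n)$.
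\end{lem}

\begin{proof}
Move the vertices independently and uniformly in their unit balls. In this proof, constants may depend on $r$. Let $\sigma,\tau$ be disjoint simplices and let $\delta\leq1$. Choose $\delta$-nets in the two sets of weights; there are at most $c\delta^{-2k}$ pairs of net points. If the images of $\sigma$ and $\tau$ come within $\delta$, then the images of some pair of net points are within $c\delta$.

Fix such a pair. Let $v_0$ be a vertex of $\sigma$ of weight $t_0\geq1/(k+1)$, and fix the other vertices. The centre of mass $x$ determines $v_0$ by the formula
\[
v_0=\exp_x\Big(-\sum_{i\geq1}\frac{t_i}{t_0}\exp_x^{-1}v_i\Big),
\]
which is Lipschitz in $x$. So the bad positions of $v_0$ form a set of diameter $\leq c\delta$. Hence $\sigma$ and $\tau$ come within $\delta$ with probability at most $c\delta^{n-2k}\leq c\delta$.

This event is only possible when $\sigma$ and $\tau$ are at bounded distance. It shares a vertex with at most $cN^2$ other such events. The Lov\'asz local lemma \cite{EL75} says that all of them can be avoided when $\delta N^2$ is small enough.
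\end{proof}

\paragraph{Choice of $R$}
We will apply Lemmas \ref{fill} and \ref{gp} to an $R$-flat metric a fixed number of times, with ranges that depend only on $n$ and not on $R$. We fix a universal $R$ much larger than all these ranges. Larger ranges will occur only in Proposition \ref{neck}, for a metric that is correspondingly flatter.

\section{A vanishing criterion by contraction}

In this section we state the inductive step and show that it implies Theorem \ref{main}.

\subsection{Cuts and the inductive step}

\begin{defn}
Let $g$ be $R$-flat, with complex $C$. A \textit{$K$-cut} consists of two based spaces $W_k$ and $W_{k-1}$ of density $\leq K$, and a linear map
\[
(\phi,w):W_k\to C_k\oplus W_{k-1}
\]
of range $\leq1$, which sends each basis element to a signed sum of at most three basis elements.
\end{defn}

Any linear map $(\phi,w)$ as above, sparse or not, defines two complexes. The \textit{lower half} $D$ lives in degrees $\leq k$:
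\[
D_k=W_k,\qquad D_{k-1}=C_{k-1}\oplus W_{k-1},\qquad D_i=C_i\quad(i<k-1).
\]
Its differential is $(\p\phi,w)$ on $W_k$, zero on $W_{k-1}$, and that of $C$ elsewhere. We extend $\phi$ to a chain map $D\to C$, by the identity on $C_{<k}$ and by zero on $W_{k-1}$. We put $Q=\Cone(\phi)$. The \textit{upper half} $E$ lives in degrees $\geq k$:
\[
E_k=C_k\oplus W_{k-1},\qquad E_{k+1}=C_{k+1}\oplus W_k,\qquad E_i=C_i\quad(i>k+1).
\]
Its differential is $(\phi,w)$ on $W_k$ and is induced by that of $C$ elsewhere. Up to a sign on $W_{k-1}$, the complex $E$ is the quotient of $Q$ by the cone of the identity of $C_{<k}$. By (H2), the projection $\pr:Q\to E$ is an equivalence. For a $K$-cut, its homotopy inverse and the homotopies have integer entries, bounded range and height $\leq K^c$.

\begin{thm}[Inductive step]\label{step}
There are universal constants $K$ and $B$, with $K$ larger than the density of any nerve, such that the following holds. Let $g$ be $R$-flat, with a $K$-cut. Then there is an $R$-flat metric $g'\geq100g$ with a $K$-cut, and there are chain maps
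\[
\cI:C\to C',\qquad \mu:D\to D',\qquad \gamma:Q'\to Q
\]
with the following properties. \\
$1.$ At the centre of each flat chart of $g$, the derivatives of $g'$ of order $\leq 2$ are bounded by $B$. \\
$2.$ The map $\cI$ is an equivalence preserving the augmentations. This map, its homotopy inverse and the homotopies have norm $\leq B$ and $g$-range $\leq R/100$. \\
$3.$ We have $\cI\phi-\phi'\mu=\p s+s\p$ with $\|s\|\leq B$. The map $\gamma$ is a homotopy inverse of
\[
e:Q\to Q',\qquad e(z,x)=(\cI z+sx,\mu x),
\]
with homotopies of norm $\leq B$. \\
$4.$ We have $\|\mu\|\leq\frac12$ and $\|\gamma\|\leq\frac12$.
\end{thm}

This is proved in Sections 3 and 4. To start the induction, let $g_0$ be a large round metric. Let $W_{k-1}=0$, and let $W_k$ be spanned by $k$-simplices whose boundaries form a basis of the $(k-1)$-cycles. This is a $K$-cut, and its lower half has the homology of a point. Iterating Theorem \ref{step} gives metrics $g_j$ and cuts for all $j\geq0$. In the rest of this section, a superscript $j$ refers to the level $j$.

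\subsection{A cone of negative curvature}

Choose a smooth function $\chi$ on $\R$ which vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and is such that $\chi''-\chi/4$ is nonnegative and compactly supported. Then $\chi'\geq\chi/2$, and $\chi,\chi',\chi''$ are $O(e^{t/2})$. Let $a$ be a large constant and let $g_{\rm can}$ be the unit round metric. Define $t_0$ by $4\sinh^2(t_0/2)g_{\rm can}=a^2g_0$, and put
\[
h_t=4\sinh^2(t/2)\,g_{\rm can}+a^2\sum_{j\geq0}\chi(t-t_0-j)^2g_j .
\]
Let $M$ be $\R^{n+1}$ with the metric $dt^2+h_t$ in polar coordinates. It is complete, and it has constant curvature $-1/4$ for $t\leq t_0$.

\begin{prop}\label{curv}
If $a$ is large enough, the sectional curvature of $M$ lies between two negative constants. For $t\in[t_0+j,t_0+j+1]$, the metrics $h_t$ and $a^2g_j$ are uniformly bi-Lipschitz.
\end{prop}

\begin{proof}
Fix $y\in Y$ and a flat chart centred at $y$ for each $g_j$. The transition from the chart of $g_{j+1}$ to that of $g_j$ has first derivative of norm $\leq1/9$ at the origin. Its second and third derivatives are bounded, by point 1 of Theorem \ref{step}. By the chain rule, a composition of $l$ such transitions has derivatives of order $\leq3$ bounded by $c\,8^{-l}$. So for $i\leq j$, the $2$-jet of $g_i$ at $y$, in the chart of $g_j$, is $O(8^{i-j})$.

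Let $t\in[t_0+j,t_0+j+1]$. The coefficient of $g_i$ in $a^{-2}h_t$ is $O(e^{j-i})$, and so are its first two derivatives. Hence $a^{-2}h_t$ has bounded derivatives of order $\leq2$ in all variables, independently of $a$ and $j$. The term of index $j-1$, or the first term if $j=0$, shows that $a^{-2}h_t\geq c^{-1}g_j$. This proves the second statement. It also shows that the curvature of $M$ is bounded, that $h_t$ has curvature $O(a^{-2})$, and that the shape operator $\mathsf S=\frac12h_t^{-1}h_t'$ has tangential covariant derivative $O(a^{-1})$.

Write $h_t=\sum\chi_i(t)^2b_i$, where the $b_i$ are fixed metrics, $\chi_i'\geq\chi_i/2$ and $\chi_i''\geq\chi_i/4$. Then $\mathsf S\geq\frac12$. By the Gauss equation, planes tangent to the spheres have curvature $\leq-\frac14+O(a^{-2})$. Let $v$ be a unit tangent vector to a sphere. The Cauchy--Schwarz inequality gives $|\mathsf Sv|^2\leq\sum\chi_i'^2b_i(v,v)$. So the plane spanned by $v$ and $\p_t$ has curvature
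\[
-\tfrac12h_t''(v,v)+|\mathsf Sv|^2\leq-\sum\chi_i\chi_i''\,b_i(v,v)\leq-\tfrac14.
\]
The mixed components of the curvature tensor are $O(a^{-1})$, by the Codazzi equation. For large $a$, all sectional curvatures are therefore $\leq-1/8$.
\end{proof}

\subsection{Vanishing of the cohomology}

Let $\Tel(C)$ be the cone of the endomorphism $1-\cI$ of $\bigoplus_{j\geq0}C^j$. Define $\Tel(D)$ and $\Tel(Q)$ in the same way, using $\mu$ and $e$. We close up the telescope at level $0$ by setting
\[
\cB=\Cone\big((\e,-\mathrm{incl}):C^0\to\R\oplus\Tel(C)\big).
\]
This is an augmented complex with a basis. A basis element of level $j$ located at $y$ is placed at the point $(t_0+j,y)$ of $M$. The remaining finitely many are placed at the origin. By Proposition \ref{curv}, the complex $\cB$ has bounded density in $M$, and its differential has bounded range and bounded entries.

\begin{lem}\label{contr}
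For $p\in J$, the $\ell^q$-completion of $\cB$ has a bounded chain contraction.
\end{lem}

\begin{proof}
All complexes in this proof are completed, and all equivalences are bounded. Since $\|\mu\|\leq\frac12$, the operator $1-\mu$ is invertible. So $\Tel(D)$ is contractible. The formula $(x,y)\mapsto(\phi x+sy,\phi y)$ defines a chain map $\Tel(D)\to\Tel(C)$, whose cone is $\Tel(Q)$ up to signs. Hence the inclusion $\Tel(C)\to\Tel(Q)$ is an equivalence.

The quotient of $\Tel(Q)$ by $Q^0$ is the cone of
\[
P-e:\bigoplus_{j\geq0}Q^j\to\bigoplus_{j\geq1}Q^j,
\]
where $P$ forgets level $0$. The map $\gamma$ is an equivalence in the opposite direction, and $\gamma(P-e)\simeq\gamma P-1$. The latter is invertible, since $\|\gamma\|\leq\frac12$. So $P-e$ is an equivalence, and so is the inclusion $Q^0\to\Tel(Q)$.

It follows that $\cB$ is equivalent to the cone of $C^0\to\R\oplus Q^0$. This finite-dimensional complex is acyclic, because $D^0$ has the homology of a point.
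\end{proof}

We call an augmented based complex over $M$ \textit{uniformly acyclic} if for every $r$ there is $r'$ with the following property: every reduced cycle $z$ located in a ball of radius $r$ bounds a chain of $\ell^1$-norm $\leq r'\|z\|_1$, located in the concentric ball of radius $r'$.

\begin{lem}\label{unif}
The complex $\cB$ is uniformly acyclic.
\end{lem}

\begin{proof}
The cycle $z$ involves a bounded number of levels. Let $j$ be the lowest. By Proposition \ref{curv}, the projection of the support to $Y$ has bounded $g_j$-diameter. Since $g_{l+1}\geq100g_l$, it has $g_i$-diameter $\leq1$ for some $i\le j$ with $j-i$ bounded, unless we first reach level $0$. In that case we put $i=0$.

By point 2 of Theorem \ref{step}, the mapping cylinder of $C^l\to C^{l+1}$ deformation retracts to $C^l$, with bounded norms and ranges. The retraction has $g_l$-range $\leq R/100$. Applying these retractions in turn, we find that $z$ is homologous to a cycle of $C^i$, through a chain of bounded size. The support moves by a $g_i$-distance at most $\frac R{100}\sum_{l\ge0}10^{-l}$. If $i>0$, we fill the new cycle by Lemma \ref{fill}. If $i=0$, we fill it in the contractible subcomplex $\Cone(\e:C^0\to\R)$. The same subcomplex takes care of cycles that meet it.
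\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cN$ be the nerve of a cover of $M$ by unit balls centred on a maximal $\frac12$-separated set. The manifold $M$ has bounded curvature and infinite injectivity radius. So the de Rham theorem for $L^p$-cohomology \cite{Pan95} identifies $L^pH^*(M)$ with the cohomology of the complex of $\ell^p$ cochains of $\cN$.

Balls of $M$ are convex, so $C(\cN)$ is uniformly acyclic, as in Lemma \ref{fill}. By Lemma \ref{unif} and induction on the degree, there are inverse equivalences between $\cB$ and $C(\cN)$ such that all maps and homotopies have bounded range and bounded entries. They extend to the $\ell^q$-completions. By Lemma \ref{contr}, the $\ell^q$ chain complex of $\cN$ is contractible, and so is its dual. Thus $L^pH^*(M)=\{0\}$ for $p\in J$.

Since $M$ is complete and oriented, the $L^q$ de Rham complex is the adjoint of the $L^p$ de Rham complex. By the closed range theorem, it is exact as well.
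\end{proof}

\section{Separating the two halves and stretching a neck}

This section contains the geometric part of Theorem \ref{step}. We start from an $R$-flat metric $g$ with a $K$-cut. The number $K$ is large, and it will be fixed only at the very end. In particular, the constants $c$ do not depend on $K$.

We call a linear map \textit{tame} if it has integer entries, height $\leq K^c$ and $g$-range bounded in terms of $n$, and if its source and target have $g$-density $\leq K^c$.

\subsection{Separation}\label{s:sep}

We will pass to a metric $\bar g=\La_0^2g$, where $\La_0\leq K^c$ is a power of two. Let $\bar T$ be a nerve of $\bar g$ and let $\bar C$ be its complex. The ladder $g,4g,16g,\dots,\bar g$ gives tame inverse equivalences $\bar\iota:C\to\bar C$ and $\bar\pi:\bar C\to C$. We write $N_r(S)$ for the closed $r$-neighbourhood of $S$ in the metric $\bar g$. For $\Omega\subset Y$, let $\bar T_\Omega$ be the subcomplex generated by the simplices that have a vertex in $\Omega$ and a vertex outside $\Omega$.

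\begin{prop}\label{sep}
There are a power of two $\La_0\in[K,K^c]$, a set $S\subset Y$, a tame linear map $\ell:\bar C\to D$, and a tame chain map $\psi_0:\bar C\to E$ that vanishes on the simplices located in $N_{3K}(S)$, with the following property. Whenever $S\subset\Omega\subset N_K(S)$, there is a tame chain map $f_0:D\to C(\bar T_\Omega)\subset\bar C$ such that: \\
$1.$ We have $\ell uf_0=1$ for every chain map $u:\bar C\to\bar C$ of $\bar g$-range $\leq K$ that preserves the augmentation. \\
$2.$ We have $\bar\iota\phi-f_0=\p s_0+s_0\p$, with $s_0$ tame. The equivalence
\[
e_0:Q\to\Cone(f_0),\qquad e_0(z,x)=(\bar\iota z+s_0x,x),
\]
followed by the chain map $(z,x)\mapsto\psi_0z$, is homotopic to $\pr$ by a tame homotopy.
\end{prop}

\begin{proof}
\textit{Step 1: a polyhedron realizing $D$.}
Start with the $(k-1)$-skeleton of $T$. For each basis element of $W_{k-1}$, attach the boundary of a $k$-simplex at a nearby vertex. For a basis element $x$ of $W_k$, the cycle $\p x$ is a signed sum of at most three fundamental classes of $(k-1)$-spheres. Since $k\geq2$, we can join these spheres by short edge paths. So $\p x$ is represented by a simplicial map from a triangulated $(k-1)$-sphere. Attach a $k$-cell along this map, triangulated as a mapping cylinder and a cone. Only finitely many local models are needed.

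We obtain a connected simplicial complex $P$ of dimension $\leq k$ and density $\leq cK$, and an inclusion $D\subset C(P)$. For each added sphere or cell, the quotient of its simplicial chains by the corresponding cellular chains is free and acyclic over $\mathbb Z$. Working with one sphere or cell at a time, we get a tame chain retraction $r_0:C(P)\to D$. It preserves the augmentations.

\textit{Step 2: general position.}
Subdivide $P$ a universal number of times, so that each barycentric coordinate of $P$ varies by less than $1/(2k+2)$ on each new simplex. Apply Lemma \ref{gp} to this subdivision. We get a map $\alpha:|P|\to Y$ and a number $K^{-c}\le\delta\le1$ with the following property:
\begin{equation}\label{close}
\text{if } d_g(\alpha(y),\alpha(y'))<\delta, \text{ the barycentric coordinates of $y$ and $y'$ differ by less than } \tfrac1{k+1}.
\end{equation}
Subdivide further, until the images of the simplices have diameter $\leq\delta/200$. Apply Lemma \ref{gp} to two disjoint copies of this subdivision, for the metric $(200/\delta)^2g$. This gives maps $\alpha_0,\alpha_1:|P|\to Y$, within $\delta/100$ of $\alpha$, whose images are at distance at least $\delta_1$, where $K^{-c}\leq\delta_1\leq\delta$. The geodesic homotopy between them also stays within $\delta/100$ of $\alpha$.

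Let $\La_0$ be the first power of two above $1000K/\delta_1$. Simplicial approximation of this homotopy in $\bar T$ gives tame maps $\phi_0,\phi_1,H:C(P)\to\bar C$ with
\[
\phi_1-\phi_0=\p H+H\p .
\]
Each of them sends a simplex $\sigma$ to a chain whose vertices are within $g$-distance $\delta/50$ of $\alpha(\sigma)$. Let $S$ be the set of vertices of $\bar T$ within $\bar g$-distance $1$ of $\alpha_0(|P|)$. All vertices occurring in $\phi_0$ lie in $S$, and no vertex occurring in $\phi_1$ lies in $N_K(S)$.

Given $\Omega$, let $1_\Omega$ be the coordinate projection onto the simplices having all their vertices in $\Omega$. Then $1_\Omega\phi_0=\phi_0$ and $1_\Omega\phi_1=0$, so that
\[
f_0:=\phi_0+\p 1_\Omega H+1_\Omega H\p=(\p1_\Omega-1_\Omega\p)H .
\]
The first expression shows that $f_0$ is a chain map preserving the augmentations. The second shows that it takes values in $C(\bar T_\Omega)$. We restrict it to $D$.

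\textit{Step 3: a left inverse.}
Let $U$ be the full subcomplex of $\bar T$ on the vertices within $g$-distance $\delta/10$ of $\alpha(|P|)$. For such a vertex $v$, choose $y(v)\in|P|$ with $d_g(v,\alpha(y(v)))\leq\delta/10$. Let $r_1(v)$ be a vertex of $P$ with the largest barycentric coordinate at $y(v)$. By \eqref{close}, this vertex has a positive coordinate at every point $y$ such that $d_g(v,\alpha(y))\leq\delta/2$. It follows that $r_1:U\to P$ is simplicial. It also follows that, for $u$ as in point 1, the chain map $r_1uf_0$ of $C(P)$ sends each simplex to a chain on its faces. A chain map of oriented chains with this property that preserves the augmentation is the identity. So point 1 holds for $\ell=r_0r_1$, extended by zero outside $U$.

\textit{Step 4: the map $\psi_0$.}
By Lemma \ref{fill}, there is a tame map $\nu:C(U)\to C$ with $\bar\pi-\phi\ell=\p\nu+\nu\p$ on $C(U)$. Define $\upsilon:\bar C\to Q$, of degree one, by $\upsilon=(\nu,\ell)$ on the simplices of $U$ and by zero on the others. On $C(U)$ we have $\p\upsilon+\upsilon\p=(\bar\pi,0)$. Hence
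\[
\psi_0=\pr\circ\big((\bar\pi,0)-\p\upsilon-\upsilon\p\big)
\]
is a chain map that vanishes on $U$. The complex $U$ contains all simplices located in $N_{3K}(S)$. In particular $\psi_0f_0=0$, so $(z,x)\mapsto\psi_0z$ is a chain map on $\Cone(f_0)$. As $\ell f_0=1$, the homotopy $(z,x)\mapsto\pr(\upsilon z)$ joins it to $\pr\circ\theta$, where
\[
\theta:\Cone(f_0)\to Q,\qquad\theta(z,x)=(\bar\pi z+\nu f_0x,\,x).
\]
The homotopy $\nu f_0$ between $\bar\pi f_0$ and $\phi$, together with $\bar\iota\bar\pi\simeq1$, provides $s_0$. The map $e_0$ is an equivalence by (H1). Finally, $\theta e_0-1$ is a tame chain map from $Q$ to its subcomplex $C$, and it is killed by $\e$. By Lemma \ref{fill} it is null-homotopic. This proves point 2.
\end{proof}

\subsection{The neck}

We now change the metric near the boundary of a suitable set $\Omega$. Put
\[
\kappa=\min\{1,\;k-n/\min J\}>0 .
\]

\begin{prop}\label{neck}
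There is a universal constant $A$ such that the following holds. Let $\bar g$ be $A$-flat and let $S\subset Y$. There is a set $\Omega$ with $S\subset\Omega\subset N_A(S)$ such that, for every power of two $\La\geq A$, there is a metric $g'\geq\La^2\bar g$, with complex $C'$, having these properties. \\
$1.$ There is a ladder of length $\leq c\log\La$ from $\bar g$ to $g'$, whose ladder maps have $\bar g$-range $\leq A$. At the centres of the flat charts of $\bar g$, the derivatives of $g'$ of order $\leq2$ are bounded by $\La^c$. \\
$2.$ There are chain maps $I:\bar C\to C'$ and $\Pi:C'\to\bar C$ preserving the augmentations, and homotopies $I\simeq\iota$ and $\Pi I\simeq1$. Here $\iota$ is the ladder map. All four have $\bar g$-range $\leq A$ and height $\leq\La^c$. \\
$3.$ The restriction of $I$ to $C(\bar T_\Omega)$ has norm $\leq c\La^{-1}$. \\
$4.$ Let $\Pi_{\rm far}$ be $\Pi$ followed by the coordinate projection onto the simplices of dimension $\geq k$ located outside $N_{2A}(S)$. Then $\|\Pi_{\rm far}\|\leq c\La^{-\kappa}$.
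\end{prop}

\begin{proof}
The constant $A$ is enlarged finitely many times during the proof.

\textit{Step 1: a regular level.}
Let $A_1$ be a large universal constant, and work first in the metric $A_1^{-2}\bar g$. Using flat charts, choose a smooth function $\rho$ equal to $-1$ on $S$ and to $1$ outside the $3$-neighbourhood of $S$, with universally bounded $C^{m+1}$-norm. We perturb it by less than $1/4$ so that
\begin{equation}\label{reg}
|\nabla\rho|\geq\eta\quad\text{on }\{|\rho|\leq\eta\},
\end{equation}
for some universal $\eta\in(0,1/4)$ which does not depend on $A_1$.

We follow the usual procedure \cite{Don96}. Cover $Y$ by unit balls $B_i$ centred on a net, and take cutoff functions $\chi_i$ equal to $1$ on $B_i$ and supported in $2B_i$. Divide the indices into a universal number of classes, in each of which the balls $2B_i$ are disjoint. For the $l$-th class, replace $\rho$ by $\rho-\sum t_i\chi_i$, where $|t_i|\leq\e_l$ and $|\rho-t_i|+|\nabla\rho|\geq\eta_l$ on $B_i$. Such numbers $t_i$ exist with $\eta_l>0$ depending only on $\e_l$. This follows from Sard's theorem and the relative compactness in $C^m$ of bounded subsets of $C^{m+1}$. Taking each $\e_l$ small with respect to the previous $\eta$'s gives \eqref{reg}.

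Put $\Omega=\{\rho<0\}$. Choose $A_1$ so large that $|d\rho|_{\bar g}\leq\eta/100$. On the zone $\{|\rho|\leq\eta\}$ we then have $|d\rho|_{\bar g}\geq c^{-1}$. Both $\Omega$ and this zone lie in $N_A(S)$. The centre of mass map sends $|\bar T_\Omega|$ into $\{|\rho|\leq\eta/10\}$.

\textit{Step 2: the metric.}
Let $b:\R\to[0,1]$ be smooth, equal to $1$ on $[-\eta/2,\eta/2]$ and supported in $(-\eta,\eta)$. Let $L=\La^{c_1}$, where the universal integer $c_1$ is chosen in Step 3. For $1\leq\tau\leq L$ put
\[
g_\tau=\La^2\big(\bar g+(\tau^{2b(\rho)}-1)\,d\rho^2\big),\qquad g'=g_L .
\]
Since $d\rho^2\leq\bar g$, we have $g_\tau\leq g_{2\tau}\leq4g_\tau$.

Near a point of the zone, take coordinates $(\rho,x_2,\dots,x_n)$, on a ball of universal size, in which $\bar g$ is uniformly positive and bounded in $C^m$. In the coordinates $y_1=\La\int\tau^{b(\rho)}d\rho$ and $y_i=\La x_i$, the coefficients of $g_\tau$ are
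\[
1+\tau^{-2b}(\bar g_{11}-1),\qquad \tau^{-b}\bar g_{1i},\qquad \bar g_{ij}\qquad(i,j\geq2).
\]
This matrix is uniformly positive. Its derivatives of order $l\leq m$ are $O((\log L/\La)^l)$. So $g_\tau$ is $R$-flat when $\La$ is large. The ladder is $\bar g,4\bar g,\dots,\La^2\bar g$, followed by the metrics $g_\tau$ for $\tau=2,4,\dots,L$. The sum $\sum\lambda_t^{-1}$ controlling its ranges is at most $2+\La^{-1}\log_2L\le 3$. This proves point 1.

\textit{Step 3: the map $I$.}
For $0\leq l<L$, let $\Sigma_l=\{\rho=l\eta/4L\}$. The function $y_1$ is $1$-Lipschitz for $g'$, so these hypersurfaces are at mutual $g'$-distance $\geq\La\eta/4$. Let $\beta_l:|\bar T_\Omega|\to\Sigma_l$ be the centre of mass map, followed by the projection along the gradient lines of $\rho$. It moves points by a bounded $\bar g$-distance. Since $d\rho$ vanishes along $\Sigma_l$, it is $c\La$-Lipschitz for $g'$ on each simplex.

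The simplicial approximations $(\beta_l)_\#:C(\bar T_\Omega)\to C'$ therefore have norm $\leq c\La^{c_0}$, where $c_0$ does not depend on $L$. Their images have disjoint supports. Hence their average $I_\Omega$ satisfies
\[
\|I_\Omega\|_{\ell^q\to\ell^q}\leq c\La^{c_0}L^{1/q-1}=c\La^{c_0}L^{-1/p}.
\]
We choose $c_1\geq(c_0+1)\max J$, and obtain $\|I_\Omega\|\leq c\La^{-1}$.

By Lemma \ref{fill} for $\bar g$, the map $\pi(\iota-I_\Omega)$ is null-homotopic on $C(\bar T_\Omega)$. As $\iota\pi\simeq1$, we get $\iota-I_\Omega=\p s'+s'\p$ there, where $s'$ has bounded $\bar g$-range and height $\leq\La^c$. Extend $s'$ by zero and put $I=\iota-\p s'-s'\p$. This gives point 3.

\textit{Step 4: the map $\Pi$.}
Let $(\chi_a)$ be a $c$-Lipschitz partition of unity for $\bar g$, indexed by the vertices of $\bar T$, with $\chi_a$ supported in $B(a,3/4)$. For each vertex $v$ of the nerve of $g'$, round the numbers $\chi_a(v)$ up or down to multiples $t_a(v)$ of $1/\La$ with sum $1$. Put $t(v)=\sum_at_a(v)\,a\in\bar C_0$. Regarding $\bar C_i$ as a subspace of $\bigwedge^{i+1}\bar C_0$, define
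\[
\Pi[v_0,\dots,v_i]=t(v_0)\wedge\dots\wedge t(v_i).
\]
The vertices $a$ that occur span a simplex of $\bar T$, since their unit balls contain $v_0$. The map $\Pi$ is a chain map, since the differential is the contraction with $\e$. Lemma \ref{fill} gives $\Pi I\simeq1$, which completes point 2.

We have $t(v_l)-t(v_0)=O(1/\La)$, so the entries of $\Pi$ in degree $i$ are $O(\La^{-i})$. Each column has at most $c$ nonzero entries. Outside the zone we have $g'=\La^2\bar g$, so each row of $\Pi_{\rm far}$ has at most $c\La^n$ nonzero entries. By Schur's test, the $\ell^q$-norm of $\Pi_{\rm far}$ in degree $i\geq k$ is at most $c\La^{n/p-i}$. This proves point 4.
\end{proof}

\begin{rem}
The condition $n>2k$ was used for general position, and the condition $p>n/k$ only in the last estimate. It is their combination that excludes $p=2$.
\end{rem}

\section{Circuits and the inductive step}

We now prove Theorem \ref{step}. We take $K$ much larger than $A$. Apply Proposition \ref{sep} to obtain $\bar g$ and $S$. Then apply Proposition \ref{neck} to obtain $\Omega$ and $g'$, and let $f_0$ be the map associated with $\Omega$. The parameter $\La$ is a power of two with $K^{c_2}\leq\La\leq2K^{c_2}$, where $c_2$ is a large universal constant chosen at the end. Exponents $c$ in expressions $K^c$ will not depend on $c_2$.

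Put
\[
f=If_0:D\to C',\qquad\psi=\psi_0\Pi=\psi_0\Pi_{\rm far}:C'\to E.
\]
The last equality holds because $E$ lives in degrees $\geq k$ and $\psi_0$ vanishes on $N_{3K}(S)$. The two propositions give
\begin{equation}\label{small}
\|f\|\leq K^c\La^{-1},\qquad\|\psi\|\leq K^c\La^{-\kappa},\qquad \ell\Pi f=1 .
\end{equation}
Moreover, $\psi$ vanishes on every simplex that occurs in $I(C(\bar T_\Omega))$. In particular $\psi f=0$, so we have a chain map
\[
\Psi:\Cone(f)\to E,\qquad\Psi(z,x)=\psi z .
\]
Let $e_1:Q\to\Cone(f)$ be $e_0$ followed by the map $(z,x)\mapsto(Iz,x)$. It is an equivalence. If $h'$ is the homotopy $\Pi I\simeq1$, then $\psi_0h'f_0=0$, again by the condition on supports. So $(z,x)\mapsto\psi_0h'z$ is a homotopy on $\Cone(f_0)$ between $\psi_0\Pi Iz$ and $\psi_0z$. By Proposition \ref{sep},
\begin{equation}\label{inv}
\Psi e_1\simeq\pr .
\end{equation}
In particular, $\Psi$ is an equivalence. It remains to turn $f$ and $\psi$ into a $K$-cut of $g'$, without losing the estimates \eqref{small}.

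\subsection{Linear circuits}

A \textit{circuit} between two based spaces is a finite directed acyclic multigraph with edges labelled $\pm1$. The basis elements of the first space are vertices without incoming edges, called \textit{inputs}. Those of the second are vertices without outgoing edges, called \textit{outputs}. The other vertices are \textit{gates}.

Given a vector of the first space, put its coordinates at the inputs. At every other vertex, put the signed sum of the values at its predecessors. We call these numbers the \textit{forward values}. The values at the outputs define the linear map computed by the circuit. Reversing the arrows, a linear form on the second space defines \textit{backward values}.

Our circuits are drawn in $Y$: vertices are points and edges are paths. The \textit{density} of a circuit is the largest number of vertices and edges meeting a closed unit ball. It does not increase when the metric increases.

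We call \textit{coarse} the spaces $C$, $\bar C$, $D$, $E$ and their direct sums. The following maps are called \textit{elementary}:
\begin{itemize}
\item[(a)] the differential and the identity of $C'$, and the four ladder maps for the ladder from $\bar g$ to $g'$;
\item[(b)] maps between coarse spaces, of bounded $g$-range and height $\leq\La^c$;
\item[(c)] maps $\bar C\to C'$ or $C'\to\bar C$, of $\bar g$-range $\leq A$ and height $\leq\La^c$.
\end{itemize}
A map between sums of coarse spaces and copies of the spaces $C'_i$ is \textit{admissible} if each of its blocks is a sum of products of elementary maps, with a universal number of terms and factors. All maps and homotopies introduced at the beginning of this section are admissible. So are those obtained from them by (H1) and (H2).

\begin{lem}\label{circ}
Suppose that $c_2$ is large enough, and then that $K$ is large enough. Let $u$ be admissible. Then, after moving the basis elements of the coarse summands by at most $1$ for $\bar g$, a multiple of $u$ by a power of two is computed by a circuit with the following properties. \\
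$1.$ Each vertex has at most two outgoing edges, and each edge joins points at $g'$-distance $\leq1$. \\
$2.$ The vertices have $g'$-density $\leq c\log^2\La$. \\
$3.$ Directed paths have length $\leq\La^c$. \\
No multiple is needed for blocks that are products of elementary maps with integer entries.
\end{lem}

\begin{proof}
Multiplication by an integer $N$ can be computed with $O(1+\log|N|)$ gates, placed at a single point, by repeated doubling and adding. We call this circuit a \textit{multiplier}. Its forward values, on an input $x$, are at most $|Nx|$. We first draw circuits for the elementary maps, with denominators cleared.

(a) A map between consecutive levels $t$ and $t+1$ of the ladder has bounded entries and range. Drawing its edges as geodesics of $g^t$ gives a circuit of bounded density for $g^t$, hence for $g'$. A ladder map uses $O(\log^2\La)$ of these circuits.

(c) Consider a map $\bar C\to C'$. For each simplex $\sigma$ of $\bar T$, choose a tree in the $1$-skeleton of the nerve of $g'$. We require it to be rooted next to $\sigma$, to pass through all vertices within $\bar g$-distance $A$ of $\sigma$, and to stay within distance $A+1$. This is possible because balls are connected. The tree copies the coordinate of $\sigma$. For each nonzero entry $(\tau,\sigma)$, place a multiplier at the location of $\tau$, joining the tree to the output $\tau$. The trees overlap boundedly, so the density is $O(\log\La)$. For a map $C'\to\bar C$, reverse the circuit of its transpose.

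(b) Use one multiplier and one geodesic edge for each nonzero entry. At most $K^c\log\La$ vertices and edges meet each $g$-unit ball.

Combine these circuits according to the expression for $u$. Let $\Gamma$ be the part formed by the circuits of type (b) and the coarse inputs and outputs. We attach $\Gamma$ to the rest by edges of length zero. There are only boundedly many of these at each simplex of $\bar T$. The rest has density $O(\log^2\La)$, so only $\Gamma$ is too dense.

Insert binary trees so that $\Gamma$ has degree $\leq3$. Subdivide it so that it is simplicial, with edges of $\bar g$-length $\leq1$. By Lemma \ref{gp}, we can move its vertices by at most $1$ so that disjoint simplices are at $\bar g$-distance $\geq(K^c\log\La)^{-c}$. This is larger than $3/\La$ when $c_2$ and $K$ are large. Then $\Gamma$ has bounded density for $\La^2\bar g$, hence for $g'$. The attaching edges become $\bar g$-geodesics of length $\leq1$, and they still have bounded density.

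Finally, insert binary trees at the vertices with more than two outgoing edges. Replace each edge by a shortest chain of points of its path in which consecutive points are at $g'$-distance $\leq1$. Non-consecutive points of such a chain are at distance $>1$. So a unit ball contains boundedly many of them, and the chain has at most $\La^c$ points. These operations multiply the density by a universal constant.
\end{proof}

\subsection{A dense cut}\label{s:dense}

Let $N_0=\La^{c_3}$, where $c_3$ is a large universal integer. In particular, $N_0I$ and $N_0\Pi$ have integer entries. Consider the complex
\[
F_i=C'_i\oplus E_{i+1},\qquad\p(z,y)=(\p z,\;N_0\psi z-\p y).
\]
Then $F_i=C'_i$ for $i<k-1$, and $F_{k-1}=C'_{k-1}\oplus E_k$. Since $\psi f=0$, we may regard $f$ as a chain map $D\to F$. Up to a shift and signs, its cone is the cone of $N_0\Psi$, which is contractible. Also $f$ is degreewise split, by \eqref{small}. By (H2) we have
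\[
F=f(D)\oplus N,
\]
where $N$ is a subcomplex with a contraction $h$ such that $h^2=0$. We extend $h$ by zero on $f(D)$, and we let $\lambda:F\to D$ be the projection. Both $h$ and $\lambda$ are admissible. Note that $F_i=N_i$ for $i>k$.

We fold $F$ into degrees $\leq k$. Put
\begin{align*}
\widehat W_k&=D_k\oplus F_k\oplus F_{k+2}\oplus F_{k+4}\oplus\cdots,\\
\widehat W_{k-1}&=E_k\oplus D_k\oplus F_{k+1}\oplus F_{k+3}\oplus\cdots .
\end{align*}
These sums have a universal number of terms. Write an element of $\widehat W_k$ as $(x,u_k,u_{k+2},\dots)$, with $u_k=(z,y)\in C'_k\oplus E_{k+1}$. Define
\begin{align*}
\widehat\phi&=N_0fx+z,\\
\widehat w&=\big(N_0\psi z-\p y,\;\;N_1\lambda u_k,\;\;N_1(hu_k+\p u_{k+2}),\;\;N_1(hu_{k+2}+\p u_{k+4}),\;\dots\big).
\end{align*}
Here $N_1$ is a power of two, chosen so that Lemma \ref{circ} gives a circuit computing $(\widehat\phi,\widehat w)$. We compute the blocks $N_0f$ and $N_0\psi$ as the products $(N_0I|_{C(\bar T_\Omega)})f_0$ and $\psi_0(N_0\Pi_{\rm far})$. The term $z$ in $\widehat\phi$ is computed by edges of length zero. Let $\widehat D$ and $\widehat E$ be the lower and upper halves defined by $(\widehat\phi,\widehat w)$.

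\begin{lem}\label{dense}
$1.$ Define $\widehat\mu:D\to\widehat D$ by $\widehat\mu=f$ in degrees $<k$, and by $\widehat\mu x=(x/N_0,0,0,\dots)$ in degree $k$. This is an equivalence, and $\widehat\phi\widehat\mu=f$. \\
$2.$ Define $\widehat\gamma:\widehat E\to E$ as $\psi$ on $C'$, as $-N_0^{-1}$ times the projection to $E_k$ on $\widehat W_{k-1}$, and as $y/N_0$ on $\widehat W_k$. This is a chain map. Its composition with the map $\Cone(f)\to\widehat E$ induced by $\widehat\mu$ is $\Psi$.
\end{lem}

\begin{proof}
1. We have $\widehat D_{k-1}=F_{k-1}\oplus D_k\oplus F_{k+1}\oplus\cdots$, and the component of the differential in $F_{k-1}$ is $\p(N_0fx+u_k)$. So $\widehat\mu$ is a degreewise split chain map with $\widehat\phi\widehat\mu=f$. Write $F_k=f(D_k)\oplus N_k$. The cokernel of $\widehat\mu$ is the direct sum of the isomorphism $N_1\lambda:f(D_k)\to D_k$ and of a second complex. Up to rescaling some summands by $N_1$, the second complex is
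\[
N_k\oplus N_{k+2}\oplus\cdots\ \xrightarrow{\ \p+h\ }\ N_{k-1}\oplus N_{k+1}\oplus\cdots\ \xrightarrow{\ \p\ }\ N_{k-2}\ \xrightarrow{\ \p\ }\ \cdots,
\]
where the second arrow vanishes on $N_{k+1}\oplus N_{k+3}\oplus\cdots$. Since $\p h+h\p=1$ and $h^2=0$ on $N$, it is contracted by $\p+h$ in degree $k-1$ and by $h$ in lower degrees. We conclude by (H2).

2. On $\widehat W_k$ we have
\[
\widehat\gamma\p=\psi(N_0fx+z)-N_0^{-1}(N_0\psi z-\p y)=\p y/N_0=\p\widehat\gamma .
\]
On $C'$ the identity is clear. The image of $\widehat\mu$ has no component in $E_k$ and no component $y$. This gives the last statement.
\end{proof}

\subsection{The sparse cut}

Let $Z$ be the set of gates of the circuit computing $(\widehat\phi,\widehat w)$. We introduce one variable and one equation for each gate:
\[
W'_k=\widehat W_k\oplus\R^Z,\qquad W'_{k-1}=\widehat W_{k-1}\oplus\R^Z .
\]
The basis of $W'_k$ consists of the inputs and the gates. The basis of $C'_k\oplus W'_{k-1}$ consists of the outputs and the gates. For a basis element $v$ of $W'_k$, put
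\[
(\phi',w')(v)=\sum_{v\to v'}\pm v'\;-\;\begin{cases}v&\text{if $v$ is a gate,}\\0&\text{if $v$ is an input,}\end{cases}
\]
where the signs are the labels of the edges. By Lemma \ref{circ}, this is a $(c\log^2\La)$-cut of $g'$. Let $D'$ and $E'$ be its two halves, and let $Q'=\Cone(\phi')$.

Define $V:\widehat D\to D'$ as the inclusion in degrees $<k$. In degree $k$, let it send a vector to its forward values at the inputs and gates. This is a chain map, and $\phi'V=\widehat\phi$. Its cokernel is a map $\R^Z\to\R^Z$ equal to $-1$ plus a nilpotent matrix. The order of nilpotency is at most $\La^c$. So $V$ is an equivalence, with bounds that depend only on $\La$.

Define $V':E'\to\widehat E$ as follows. On $W'_k$ it is the projection to $\widehat W_k$. It is the identity on $C'$ and on $\widehat W_{k-1}$. It sends a gate $v\in W'_{k-1}$ to the vector of outputs obtained by placing the value $1$ at $v$ and propagating it forward. This is a chain map, and it is a left inverse of the map $\widehat E\to E'$ induced by $V$.

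We can now define the maps of Theorem \ref{step}. Choose a tame homotopy inverse $\pr^{-1}$ of $\pr$, and put
\[
\cI=I\bar\iota,\qquad s=Is_0,\qquad\mu=V\widehat\mu,\qquad\gamma=\pr^{-1}\,\widehat\gamma\,V'\,\pr' .
\]
Since $\phi'\mu=f$, we have $\cI\phi-\phi'\mu=\p s+s\p$. The maps $\cI$ and $\mu$ are equivalences, hence so is $e$. By Lemma \ref{dense} and \eqref{inv},
\begin{equation}\label{ge}
\gamma e=\pr^{-1}\Psi e_1\simeq1 .
\end{equation}

\begin{lem}\label{norms}
If $c_3$ is large enough, then $\|\mu\|$ and $\|\gamma\|$ are at most $cK^c\La^{-\kappa}\log\La$.
\end{lem}

\begin{proof}
In degrees $<k$ we have $\mu=f$, and \eqref{small} applies. In degree $k$, the vector $\mu x$ consists of the forward values for the input $(x/N_0,0,\dots)$. These vanish outside the circuit for $(N_0I)f_0$, which has two parts.

The first part consists of the inputs, the circuit for $f_0$, the attaching edges and the trees. It has at most $\La^{c}$ vertices in each $g$-unit ball. Each of its values is at most $K^c$ times the largest nearby coordinate of $x/N_0$. These exponents do not depend on $c_3$. So this part has norm $\leq\La^{-1}\|x\|$ when $c_3$ is large.

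The second part consists of the multipliers. The multiplier for the entry $(\tau,\sigma)$ has $O(\log\La)$ gates, whose values are at most $|I_{\tau\sigma}|\,|(f_0x)_\sigma|$. By point 3 of Proposition \ref{neck},
\[
\sum_{\tau,\sigma}|I_{\tau\sigma}|^q|(f_0x)_\sigma|^q=\sum_\sigma\|I\sigma\|^q|(f_0x)_\sigma|^q\leq(c\La^{-1})^q\|f_0x\|^q .
\]
This proves the estimate for $\mu$.

For $\gamma$, it is enough to bound $\widehat\gamma V'$. On all summands except $\R^Z\subset E'_k$, this map is given by $\psi$ or by $N_0^{-1}$ times a coordinate projection. For the remaining summand we estimate the transpose, in $\ell^p$-norms. Let $\xi$ be a linear form on $E_k$. The coordinates of $\xi\widehat\gamma V'$ on the gates are the backward values for the following form on the outputs: $\xi\psi$ on $C'_k$, $-\xi/N_0$ on $E_k$, and zero elsewhere.

The circuit for $N_0f$ ends at simplices on which $\psi$ vanishes, so its backward values are zero. The only nonzero backward values occur in the circuit for $\psi_0(N_0\Pi_{\rm far})$, in the circuit for $\p y$, and in the bounded binary trees which feed these circuits and the term $z$ from the inputs. The first of these is the reverse of a circuit of the type just considered. The same argument, with point 4 of Proposition \ref{neck}, bounds its backward values in norm by $cK^c\La^{-\kappa}\log\La\,\|\xi\|$. The second is a circuit of type (b) that does not depend on $N_0$, and it is fed with $-\xi/N_0$. So it contributes at most $\La^{-1}\|\xi\|$ when $c_3$ is large. The values in the binary trees are sums of boundedly many of the previous ones and of coordinates of $\xi\psi$.
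\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
We fix the constants in the following order. First choose $c_3$ as in Lemma \ref{norms}. Then choose $c_2$ so large that Lemma \ref{circ} applies and that $K^c\La^{-\kappa}\leq K^{-1}$, where $c$ is the exponent in Lemma \ref{norms}. Finally take $K$ so large that all previous requirements hold and that
\[
cK^{-1}\log\La\leq\tfrac12,\qquad c\log^2\La\leq K .
\]
This is possible because $\log\La\leq c_2\log K+1$.

The first inequality gives point 4. The second shows that $(\phi',w')$ is a $K$-cut. Point 1 and the inequality $g'\geq100g$ follow from Proposition \ref{neck}. The maps and homotopies in point 2 are composed of the ladder maps from $g$ to $\bar g$, whose $g$-ranges depend only on $n$, and of maps of $g$-range $\leq cA/\La_0\le 1$. So their ranges are at most $R/100$. Point 3 follows from \eqref{ge} and the fact that $e$ is an equivalence. All the maps and homotopies involved have densities, ranges and entries bounded in terms of $K$ and $\La$, which are now universal. This gives the constant $B$.
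\end{proof}

\begin{thebibliography}{Don96}

\bibitem[BK98]{BK98} I. Babenko and M. Katz, \emph{Systolic freedom of orientable manifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{31} (1998), 787--809.

\bibitem[CT11]{CT11} Y. Cornulier and R. Tessera, \emph{Contracting automorphisms and $L^p$-cohomology in degree one}, Ark. Mat. \textbf{49} (2011), 295--324.

\bibitem[Don96]{Don96} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem[EL75]{EL75} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on $3$-chromatic hypergraphs and some related questions}, Infinite and finite sets, Vol. II, North-Holland, 1975, pp. 609--627.

\bibitem[FH21]{FH21} M. Freedman and M. B. Hastings, \emph{Building manifolds from quantum codes}, Geom. Funct. Anal. \textbf{31} (2021), 855--894.

\bibitem[FW01]{FW01} M. Farber and S. Weinberger, \emph{On the zero-in-the-spectrum conjecture}, Ann. of Math. (2) \textbf{154} (2001), 139--154.

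\bibitem[GG12]{GG12} M. Gromov and L. Guth, \emph{Generalizations of the Kolmogorov--Barzdin embedding estimates}, Duke Math. J. \textbf{161} (2012), 2549--2603.

\bibitem[Gro86]{Gro86} M. Gromov, \emph{Large Riemannian manifolds}, Curvature and topology of Riemannian manifolds, Lecture Notes in Math. 1201, Springer, 1986, pp. 108--121.

\bibitem[Gro93]{Gro93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, Geometric group theory, Vol. 2, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[GT08]{GT08} V. Gol'dshtein and M. Troyanov, \emph{On the $L_{q,p}$-cohomology of Riemannian manifolds with negative curvature}, arXiv:0805.1845.

\bibitem[Kar77]{Kar77} H. Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. \textbf{30} (1977), 509--541.

\bibitem[Lot96]{Lot96} J. Lott, \emph{The zero-in-the-spectrum question}, Enseign. Math. (2) \textbf{42} (1996), 341--376.

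\bibitem[Pan89]{Pan89} P. Pansu, \emph{Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e $1$}, Rend. Sem. Mat. Univ. Politec. Torino, Special Issue (1989), 95--120.

\bibitem[Pan95]{Pan95} P. Pansu, \emph{Cohomologie $L^p$ : invariance sous quasiisom\'etries}, preprint, 1995.

\bibitem[Pan08]{Pan08} P. Pansu, \emph{Cohomologie $L^p$ et pincement}, Comment. Math. Helv. \textbf{83} (2008), 327--357.

\bibitem[Ran85]{Ran85} A. Ranicki, \emph{The algebraic theory of finiteness obstruction}, Math. Scand. \textbf{57} (1985), 105--126.

\bibitem[Ste24]{Ste24} M. A. Stern, \emph{$L_p$-cohomology and the geometry of $p$-harmonic forms}, arXiv:2403.19481.

\bibitem[Val79]{Val79} L. G. Valiant, \emph{Completeness classes in algebra}, Proceedings of the 11th ACM Symposium on Theory of Computing, 1979, pp. 249--261.

\bibitem[Yu97]{Yu97} G. Yu, \emph{Zero-in-the-spectrum conjecture, positive scalar curvature and asymptotic dimension}, Invent. Math. \textbf{127} (1997), 99--126.

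\end{thebibliography}

\end{document}
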